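\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\sbs}{\mathrm{SB}}
\newcommand{\sd}{\mathrm{SD}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\sz}{\mathrm{Sz}}

\begin{document}

\title{Lipschitz quotients of Banach spaces with non-separable dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\footnotetext[1]{2020 \textit{Mathematics Subject Classification}: 46B80, 46B22, 03E15.}
\footnotetext[2]{\textit{Key words}: Lipschitz quotients, non-separable dual,
Szlenk derivative, selection.}

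\maketitle

\begin{abstract}
We prove that if $X$ is a separable Banach space with non-separable dual, then every
separable Banach space is a Lipschitz quotient of $X$. In particular, a space not
containing $\ell_1$ can have $\ell_1$ as a Lipschitz quotient.
\end{abstract}


\section{Introduction}

\noindent \textbf{(A)} A Lipschitz map $f:X\to Y$ between metric spaces is a
\textit{Lipschitz quotient map} if there is a constant $C$ such that for all $x\in X$
and $y\in Y$ one can find $x'\in X$ with
\[ f(x')=y \ \text{ and } \ d(x,x')\leq C\, d\big(f(x),y\big). \]
In this case $Y$ is called a \textit{Lipschitz quotient} of $X$. Two theorems frame what
is known about the size of the Lipschitz quotients of a separable Banach space. The first
is due to S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss and G. Schechtman
\cite{BJLPS}, and the second to the last four of these authors \cite{JLPS}.
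\begin{enumerate}
\item[\textbf{(R1)}] \textit{If a Banach space has separable dual, then so does every
Banach space which is a Lipschitz quotient of it.}
\item[\textbf{(R2)}] \textit{If a separable Banach space $X$ contains $\ell_1$, then every
separable complete geodesic metric space, and hence every separable Banach space, is a
Lipschitz quotient of $X$.}
\end{enumerate}
Y. Dutrieux \cite{Du} made (R1) quantitative by descriptive set-theoretic methods. To the
best of our knowledge, the hypothesis of (R2) has not been weakened (see \cite{KQ} for a
recent discussion of universality for Lipschitz quotients).
\medskip

\noindent \textbf{(B)} Neither theorem applies to the separable spaces which have
non-separable dual and do not contain $\ell_1$. So there are two candidates for the
dividing line, according to which of the two theorems has a converse.
\begin{enumerate}
\item[\textbf{(Q1)}] Must a separable Banach space having $\ell_1$ as a Lipschitz quotient
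contain $\ell_1$?
\item[\textbf{(Q2)}] Is $\ell_1$ a Lipschitz quotient of every separable Banach space with
non-separable dual?
\end{enumerate}
The linear theory points to (Q1), since a linear quotient of a space without $\ell_1$ is
again a space without $\ell_1$. We show that it is (Q2) which has an affirmative answer.
\begin{thm}
\label{t1} Let $X$ and $Y$ be separable Banach spaces, and suppose that $X^*$ is
non-separable. Then $Y$ is a Lipschitz quotient of $X$. More precisely, there is a
$9$-Lipschitz map $f:X\to Y$ such that for all $x\in X$ and $y\in Y$ there is $x'\in X$
with $f(x')=y$ and $\|x-x'\|\leq 5120\,\|f(x)-y\|$.
\end{thm}
Together with (R1), this determines the separable Banach spaces which are universal for
Lipschitz quotients.

One step of our proof resembles the method of P. Dodos in \cite{Do}: one iterates a Szlenk type
derivative on a weak* compact set and selects functionals from the derived sets. In
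\cite{Do} the sets are norm separable, and the derivative exhausts them. We apply it to
a dual ball which is not norm separable, and we select the functionals from the part
that survives. This gives a system, of the kind introduced by C. Stegall \cite{St},
which maps $X$ to a space of functions on a tree. The resulting operator need not be onto
any large space. All we know is that the indicator function of each cone of the tree can
be approximately lifted to $X$, with a uniform bound. The main work is to construct a
quotient map for which a bounded number of such lifts suffices at each step.

To be precise, let $\Sigma=\nn^{<\nn}$. For $t\in\Sigma$ let $\Sigma_t$ be the set of all
extensions of $t$ (including $t$), and let $\chi_t$ be its indicator function. If
$t\neq\varnothing$, let $t^-$ be the immediate predecessor of $t$. Call
$x\in\ell_\infty(\Sigma)$ \textit{regular} if for every $\delta>0$ all but finitely many
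$t\neq\varnothing$ satisfy
\begin{equation}
\label{e1} |x(w)-x(t^-)|\leq\delta \ \text{ for every } w\in\Sigma_t.
\end{equation}
\begin{prop}
\label{p2} For every separable Banach space $Y$ there is a $9$-Lipschitz map
$F:\ell_\infty(\Sigma)\to Y$ with the following property. If $x$ is regular, $v\in Y$ and
$\ee>0$, then there are $t_1,t_2,t_3\in\Sigma$ and $a_1,a_2,a_3\in\rr$ such that
\[ \sum_{i=1}^3|a_i|\leq 256\,\|v\| \ \text{ and } \
\Big\| F\Big(x+\sum_{i=1}^3 a_i\chi_{t_i}\Big)-F(x)-v\Big\|\leq\ee. \]
\end{prop}
The idea of passing through a densely branching system of rays comes from \cite{JLPS}.
The new point in Proposition \ref{p2} is that three cones are enough, however many
branchings have already taken place. This is what allows us to dispense with $\ell_1$.
We have not tried to optimize the constants.

\subsection{Notation} All Banach spaces are real, and $\nn=\{0,1,2,\dots\}$. We write
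$s\sqsubseteq t$ when $s$ is an initial segment of $t$. For $x\in\ell_\infty(\Sigma)$ and
$A\subseteq\Sigma$ we set $\osc(x,A)=\sup_A x-\inf_A x$. The Szlenk index of $X$ (see
\cite{Sz}) is denoted by $\sz(X)$. We follow \cite{Ke} for descriptive set theory. In
particular, $\sbs$ is the standard Borel space of separable Banach spaces, and $\sd$
consists of its members with separable dual.

\subsection{The answer to question (Q1)} The tree space $JT$ of R. C. James \cite{Ja} is
separable, has non-separable dual, and does not contain $\ell_1$ (see also \cite{LS}). By
Theorem \ref{t1}, the space $\ell_1$ is a Lipschitz quotient of $JT$. Thus (Q1) has a
negative answer, and the property of not containing $\ell_1$ does not pass to Lipschitz
quotients.


\section{Proof of Proposition \ref{p2}}

We may assume that $Y\neq\{0\}$. Fix a countable dense subset $D$ of the unit sphere of
$Y$. To each node $t\neq\varnothing$ we attach a node $\pi(t)\sqsubseteq t^-$, a real
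number $p(t)$ and a vector $y(t)\in D$. The vector $y(\varnothing)\in D$ is arbitrary. One
should picture $t$ as a ray with direction $y(t)$ which leaves the ray $\pi(t)$ at the
position $p(t)$. The root is a whole line. Accordingly, we put $J_\varnothing=\rr$ and
$J_c=(0,\infty)$ for $c\neq\varnothing$.

Write $c\preceq s$ if $c=\pi^n(s)$ for some $n\geq 0$. This is a second tree order on
$\Sigma$, and $c\preceq s$ implies $c\sqsubseteq s$. For $c\preceq s$ define the
\textit{exit position} $e_c(s)$ as follows: $e_c(c)=+\infty$, and if $s\neq c$, then
$e_c(s)=p(u)$, where $u$ is the unique node with $\pi(u)=c$ and $u\preceq s$. We require
the following.
\begin{enumerate}
\item[(L1)] If $t\neq\varnothing$ and $c=\pi(t)$, then $c\preceq t^-$, $p(t)\in J_c$ and
$p(t)<e_c(t^-)$.
\item[(L2)] The function $p$ is one-to-one.
\item[(L3)] Let $c\preceq s$, let $y\in D$, and let $I$ be a non-empty open interval
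contained in $J_c\cap(-\infty,e_c(s))$. Then there are infinitely many $t$ with $t^-=s$,
$\pi(t)=c$, $y(t)=y$ and $p(t)\in I$.
\end{enumerate}
Such labels are chosen level by level. Once $s$ and its predecessors are labelled, the
triples $(c,y,I)$ as in (L3), with $I$ having rational endpoints, form a non-empty
countable set. We distribute them among the immediate successors of $s$, using each
infinitely often. We then pick the numbers $p(t)$ of the new level one at a time in the
assigned intervals, avoiding the countably many values already used.

For $c\in\Sigma$, and for $t\neq\varnothing$, set
\[ A_c=\{s: c\preceq s\} \ \text{ and } \
C_t=\big\{s\in A_{\pi(t)}: e_{\pi(t)}(s)>p(t)\big\}. \]
Note that $c\in A_c\subseteq\Sigma_c$.
\begin{lem}
\label{l3} The sets $A_c$ and $C_t$ have the following properties.
\begin{enumerate}
\item[(i)] If $s\in A_c$ and $c\sqsubseteq s'\sqsubseteq s$, then $s'\in A_c$ and
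$e_c(s')\geq e_c(s)$.
\item[(ii)] If $t\neq\varnothing$ and $c=\pi(t)$, then $A_t=\{s\in A_c:e_c(s)=p(t)\}$,
$c\in C_t$ and $C_t\cap\Sigma_t=\varnothing$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) It suffices to treat the case $s\neq c$ and $s'=s^-$. By (L1) we have
$c\preceq\pi(s)\preceq s^-$, so $s^-\in A_c$. If $\pi(s)=c$, then
$e_c(s)=p(s)<e_c(s^-)$. Otherwise $e_c(s)=e_c(\pi(s))=e_c(s^-)$.

(ii) The description of $A_t$ follows from (L2), and $c\in C_t$ because $e_c(c)=+\infty$.
If $s\in A_c\cap\Sigma_t$, then (i) gives $e_c(s)\leq e_c(t)=p(t)$, so $s\notin C_t$.
\end{proof}
We now define several real functions on $\ell_\infty(\Sigma)$. Put $R_\varnothing=0$. For
$t\neq\varnothing$, with $c=\pi(t)$, define recursively
\begin{align}
M_t(x)&=\sup_{s\in A_t}x(s), \qquad N_t(x)=\sup_{s\in C_t}x(s), \notag\\
R_t&=\min\Big\{ R_c-p(t),\ \tfrac14\big(p(t)-R_c-N_t\big)-M_t\Big\}, \label{e2}\\
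m_t&=R_t+M_t=\min\Big\{ R_c+M_t-p(t),\ \tfrac14\big(p(t)-R_c-N_t\big)\Big\}. \label{e3}
\end{align}
For every $t\in\Sigma$ let
\[ G_t(x)=\sup_{s\in A_t}\min\big\{R_t(x)+x(s),\ e_t(s)\big\}. \]
Finally, set $\Psi_\varnothing=G_\varnothing$, and $\Psi_t=\max\{G_t,0\}$ for
$t\neq\varnothing$. The number $\Psi_t(x)$ will be the distance travelled along the ray
$t$. We say that $t$ is \textit{active} at $x$ if $t=\varnothing$ or $m_t(x)>0$.
\begin{lem}
\label{l4} Each $R_t$ is $2$-Lipschitz, and each $m_t$ and each $\Psi_t$ is
$3$-Lipschitz. Moreover, for every $x\in\ell_\infty(\Sigma)$ the following hold.
\begin{enumerate}
\item[(i)] A node $t\neq\varnothing$ is active at $x$ if and only if $\Psi_t(x)>0$.
\item[(ii)] If $t\neq\varnothing$ is active at $x$, then so is $\pi(t)$, and
\[ \Psi_{\pi(t)}(x)=p(t), \qquad 0<4m_t(x)<M_t(x)-N_t(x). \]
\item[(iii)] The nodes active at $x$ form a finite or infinite sequence
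$\varnothing=c_0,c_1,\dots$ with $\pi(c_{j+1})=c_j$.
\item[(iv)] If $t\neq\varnothing$, then $\sum_{u\in A_t}\Psi_u(x)\leq\max\{m_t(x),0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
The functions $M_t$ and $N_t$ are $1$-Lipschitz. If $R_c$ is $2$-Lipschitz, then the
second entry of the minimum in (\ref{e2}) has Lipschitz constant at most
$\frac14(2+1)+1<2$. The Lipschitz estimates follow by induction.

(i) We have $G_t\leq m_t$. Conversely, if $m_t(x)>0$, then $R_t(x)+x(s)>0$ for some
$s\in A_t$. Since $e_t(s)>0$, we get $G_t(x)>0$.

(ii) Let $c=\pi(t)$. By (\ref{e3}),
\[ R_c(x)+N_t(x)<p(t)<R_c(x)+M_t(x). \]
By the right-hand inequality and Lemma \ref{l3}(ii), some term in the supremum defining
$G_c(x)$ equals $p(t)$. No term is larger: for $s\in C_t$ this follows from the left-hand
inequality, and for the other $s\in A_c$ we have $e_c(s)\leq p(t)$. Hence $G_c(x)=p(t)$.
As $p(t)\in J_c$, we obtain $\Psi_c(x)=p(t)$, and $c$ is active by (i). Finally,
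$4m_t(x)\leq p(t)-R_c(x)-N_t(x)<M_t(x)-N_t(x)$.

(iii) By (ii) and (L2), for each $c$ there is at most one active $t$ with $\pi(t)=c$.

(iv) If $t$ is not active, then no member of $A_t$ is, and the sum vanishes. Suppose that
$t=c_j$, and let $c_n$ be active with $n\geq j$. By (ii), by (\ref{e2}) and by the
inclusion $A_{c_n}\subseteq A_t$,
\[ \sum_{i=j}^n\Psi_{c_i}(x)\leq\sum_{i=j+1}^n p(c_i)+R_{c_n}(x)+M_{c_n}(x)
\leq R_t(x)+M_t(x)=m_t(x). \qedhere \]
\end{proof}
By parts (iii) and (iv), the series
\[ F(x)=\sum_{t\in\Sigma}\Psi_t(x)\,y(t) \]
converges absolutely for every $x\in\ell_\infty(\Sigma)$. This is the map of Proposition
\ref{p2}.
\begin{lem}
\label{l5} The map $F$ is $9$-Lipschitz.
\end{lem}
\begin{proof}
Let $x,x'\in\ell_\infty(\Sigma)$. If infinitely many nodes are active at both points, then
the two sequences of active nodes coincide, and $F(x)=F(x')$ by Lemma \ref{l4}(ii).
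Otherwise, let $c$ be the last node active at both points. The terms of the series indexed
by the nodes $u\prec c$ are the same at $x$ and at $x'$. The terms indexed by $c$ differ
by at most $3\|x-x'\|$.

Suppose that some $t$ with $\pi(t)=c$ is active at $x$. Then $m_t(x')\leq 0$. By Lemma
\ref{l4}(iv), the norms of the remaining terms of $F(x)$ add up to at most
\[ m_t(x)\leq m_t(x)-m_t(x')\leq 3\|x-x'\|. \]
If there is no such $t$, these terms vanish. The same argument applies to $F(x')$.
\end{proof}
The next two lemmas are the core of the proof. The first says that, at a regular point,
a ray with any prescribed direction is about to become active.
\begin{lem}
\label{l6} Let $x$ be regular, $y\in D$ and $\delta>0$. Then there is $t\neq\varnothing$
such that $c=\pi(t)$ is active at $x$ and
\begin{enumerate}
\item[(a)] $y(t)=y$ and $|p(t)-\Psi_c(x)|\leq\delta$,
\item[(b)] $-7\delta\leq m_t(x)\leq\delta$,
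\item[(c)] $\osc(x,\Sigma_t)\leq 2\delta$,
\item[(d)] $\sum_{u\in A_c\setminus\{c\}}\Psi_u(x)\leq\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
We first choose an active node $c$ such that
\begin{equation}
\label{e4} m_u(x)\leq\delta \ \text{ whenever } \pi(u)=c.
\end{equation}
If there is a last active node, it will do. Otherwise, by regularity, some active $c$
satisfies $\osc(x,\Sigma_c)\leq\delta$. If $u$ is active and $\pi(u)=c$, then
$A_u\cup C_u\subseteq\Sigma_c$, so (\ref{e4}) follows from Lemma \ref{l4}(ii). Condition
(d) and the upper bound in (b) are consequences of (\ref{e4}) and Lemma \ref{l4}(iii),
(iv).

Put $q=\Psi_c(x)$ and $g(w)=R_c(x)+x(w)$. Since $c$ is active, we have $q\in J_c$ and
$q=\sup_{w\in A_c}\min\{g(w),e_c(w)\}$. In particular,
\begin{equation}
\label{e5} g(w)\leq q \ \text{ for all } w\in A_c \text{ with } e_c(w)>q.
\end{equation}
In each of the two cases below we specify a node $s\in A_c$ and an interval $I$ as in
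(L3), with $I\subseteq(q-\delta,q+\delta)$. By (L3) and regularity, we can then choose $t$
satisfying (\ref{e1}) with $t^-=s$, $\pi(t)=c$, $y(t)=y$ and $p(t)\in I$. Conditions (a)
and (c) hold for such a $t$, and $g(t)\geq g(s)-\delta$. Only the lower bound in (b) will
need to be checked.
\medskip

\noindent \textsc{Case 1.} \textit{Every $w\in A_c$ with $e_c(w)=q$ satisfies
$g(w)\leq q+\delta$.} Let $\Phi\subseteq\Sigma$ be a finite set, closed under initial
segments, which contains $c$ and all nodes violating (\ref{e1}). For $w\in A_c$ let
$\bar w$ be the longest initial segment of $w$ lying in $\Phi$. By (\ref{e1}) and Lemma
\ref{l3}(i),
\[ \bar w\in A_c, \qquad e_c(\bar w)\geq e_c(w), \qquad |g(\bar w)-g(w)|\leq\delta. \]
Take $w_n\in A_c$ with $\min\{g(w_n),e_c(w_n)\}\to q$. Infinitely many $\bar w_n$ are equal
to the same node $s$, and so $e_c(s)\geq q$ and $g(s)\geq q-\delta$. Let
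$I=(q',q)\subseteq J_c$, where $q-\delta\leq q'<q$ and $I$ contains none of the finitely
many values $e_c(w)$ with $w\in\Phi\cap A_c$.

Let $t$ be chosen as above. Then $R_c(x)+M_t(x)-p(t)\geq g(t)-q\geq-2\delta$. If
$w\in C_t$, then $e_c(\bar w)>q'$, whence $e_c(\bar w)\geq q$. By (\ref{e5}) and the case
hypothesis, $g(w)\leq g(\bar w)+\delta\leq q+2\delta$. Thus
$p(t)-R_c(x)-N_t(x)\geq-3\delta$, and (\ref{e3}) gives $m_t(x)\geq-2\delta$.
\medskip

\noindent \textsc{Case 2.} \textit{Some $w\in A_c$ satisfies $e_c(w)=q$ and
$g(w)>q+\delta$.} Then $w\in A_u$ for a node $u$ with $\pi(u)=c$ and $p(u)=q$, and
$R_c(x)+M_u(x)-p(u)>\delta$. By (\ref{e3}) and (\ref{e4}) we must have
$R_c(x)+N_u(x)\geq q-4\delta$. Pick $s\in C_u$ with $g(s)\geq q-5\delta$. As $e_c(s)>q$,
we may take $I=\big(q,\min\{q+\delta,e_c(s)\}\big)$.

For the resulting $t$ we have $R_c(x)+M_t(x)-p(t)\geq g(t)-q-\delta\geq-7\delta$.
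Moreover, $R_c(x)+N_t(x)\leq q<p(t)$ by (\ref{e5}). Hence $m_t(x)\geq-7\delta$.
\end{proof}
The second lemma says that $m_t$ can be increased at a rate which does not depend on the
number of rays preceding $t$.
\begin{lem}
\label{l7} Let $x$ be regular, let $t\neq\varnothing$ be such that $\pi(t)$ is active at
$x$, and let $\eta>0$. Suppose that $m_t(x)\geq-\eta$ and $\osc(x,\Sigma_t)\leq\eta$.
Then for every $h\geq 8\eta$ there is a function
\[ z=h\,(2\chi_t+\chi-\chi_\varnothing), \]
where either $\chi=0$, or $\chi=\chi_s$ with $\Sigma_s\cap\Sigma_t=\varnothing$, such that
$m_t(x+z)\geq m_t(x)+h/32$.
\end{lem}
\begin{proof}
Let $\varnothing=c_0,c_1,\dots,c_k=t$ satisfy $\pi(c_j)=c_{j-1}$. The nodes
$c_0,\dots,c_{k-1}$ are active at $x$. For $1\leq j\leq k$ abbreviate $M_j=M_{c_j}$ and
$N_j=N_{c_j}$, and put
\[ \sigma_j=p(c_1)+\dots+p(c_j), \qquad S_j=R_{c_j}+\sigma_j. \]
Let also $S_0=Q_0=0$ and
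\[ Q_j=\tfrac14(\sigma_j-S_{j-1}-N_j)-M_j+\sigma_j \qquad (1\leq j\leq k). \]
In this notation (\ref{e2}) reads
\begin{equation}
\label{e6} S_j=\min\{S_{j-1},Q_j\}=\min\{Q_0,\dots,Q_j\}.
\end{equation}
We have $M_1\geq\dots\geq M_k$. Let $i\in\{1,\dots,k\}$ be least with
$M_i(x)<M_k(x)+h$, and choose $l\in\{0,\dots,i-1\}$ with $S_{i-1}(x)=Q_l(x)$.

If $l=0$, we take $\chi=0$. Suppose that $l\geq1$, so that $M_l(x)\geq M_k(x)+h$. Set
\[ b=\max\Big\{ M_l(x)-\eta,\ \sup_{\Sigma_t}x,\ N_{l+1}(x),\dots,N_k(x)\Big\}. \]
Then $b<M_l(x)$. Indeed, $\sup_{\Sigma_t}x\leq M_k(x)+\eta$. For $l<j<k$ we have
$N_j(x)<M_j(x)\leq M_l(x)$ by Lemma \ref{l4}(ii). Lastly, (\ref{e3}) and the inequality
$m_t(x)\geq-\eta$ give $N_k(x)\leq M_k(x)+5\eta$.

Pick $s_0\in A_{c_l}$ with $x(s_0)>b$. By (L3) and regularity, there is a node $s$ with
$s^-=\pi(s)=s_0$ such that $x>b$ throughout $\Sigma_s$. We take $\chi=\chi_s$. Notice that
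$s\in A_{c_l}$. By the definition of $b$, the set $\Sigma_s$ is disjoint from $\Sigma_t$
and from $C_{c_j}$ for $j>l$. For $1\leq j\leq l$ it is disjoint from $C_{c_j}$ by Lemma
\ref{l3}(ii), since $\Sigma_s\subseteq\Sigma_{c_j}$.

The same lemma shows that $\Sigma_t$ is disjoint from every $C_{c_j}$. So, whatever the
value of $l$, the function $z$ equals $h$ on $\Sigma_t$, takes values in $\{0,-h\}$ off
$\Sigma_t$, and equals $-h$ on every $C_{c_j}$. For a function $H$ on
$\ell_\infty(\Sigma)$ write $\Delta H=H(x+z)-H(x)$.
\medskip

\noindent \textsc{Claim.} \textit{We have $\Delta M_k=h$, and
\begin{enumerate}
\item[(1)] $0\leq\Delta M_j\leq h$ for $i\leq j\leq k$,
\item[(2)] $\Delta M_j\leq\eta$ for $1\leq j<i$,
\item[(3)] $\Delta M_l\geq-\eta$ if $l\geq1$.
\end{enumerate}}
\medskip

\noindent \textit{Proof of the claim.} The first assertion holds because
$A_t\subseteq\Sigma_t$. For $j\geq i$ we have $M_j(x+z)\geq M_k(x)+h>M_j(x)$, while
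$\|z\|=h$. This proves (1). For $1\leq j<i$,
\[ M_j(x+z)\leq\max\{M_j(x),\ M_k(x)+\eta+h\}\leq M_j(x)+\eta, \]
which is (2). Finally, $z(s)=0$ gives $M_l(x+z)\geq x(s)>M_l(x)-\eta$.
\hfill $\lozenge$
\medskip

\noindent Since $\Delta N_j=-h$, we have
\begin{equation}
\label{e7} \Delta Q_j=\tfrac14(h-\Delta S_{j-1})-\Delta M_j \qquad (1\leq j\leq k).
\end{equation}
Each $S_j$ is $2$-Lipschitz, so the first term on the right lies in $[-h/4,3h/4]$.

By (\ref{e6}) and the choice of $l$ we have $\Delta S_{i-1}\leq\Delta Q_l$. This is $0$ if
$l=0$, and at most $3h/4+\eta\leq 7h/8$ if $l\geq1$, by (3). For $j\geq i$, part (1) gives
$\Delta Q_j\leq 3h/4$, and (\ref{e6}) gives
$\Delta S_j\leq\max\{\Delta S_{j-1},\Delta Q_j\}$. By induction,
$\Delta S_{j-1}\leq 7h/8$ for $i\leq j\leq k$. Returning to (\ref{e7}) and using (1)
again, we obtain
\[ \Delta Q_j\geq\frac{h}{32}-h \qquad (i\leq j\leq k). \]
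For $1\leq j<i$, part (2) yields the better bound $\Delta Q_j\geq-h/4-\eta\geq-3h/8$, and
$\Delta Q_0=0$. Hence $\Delta S_k\geq\min_j\Delta Q_j\geq h/32-h$. Since
$m_t=S_k-\sigma_k+M_k$ and $\Delta M_k=h$, the lemma follows.
\end{proof}
\begin{proof}[Proof of Proposition \ref{p2}]
The map $F$ is $9$-Lipschitz by Lemma \ref{l5}. Let $x$, $v$ and $\ee$ be given. We may
assume that $r=\|v\|>0$. Choose $y\in D$ with $\|v-ry\|\leq\ee/2$, and $\delta>0$ with
$7\delta\leq r$ and $12\delta\leq\ee$. Let $t$ and $c=\pi(t)$ be given by Lemma \ref{l6}.
Apply Lemma \ref{l7} with $\eta=7\delta$ and $h=64r$. The resulting $z$ satisfies
\[ m_t(x)\leq\delta<r\leq 2r-7\delta\leq m_t(x+z). \]
By continuity there is $\lambda\in[0,1]$ such that $x'=x+\lambda z$ satisfies
$m_t(x')=r$. The function $\lambda z$ is a combination of at most three functions
$\chi_u$, and the absolute values of the coefficients add up to at most $4h=256r$.

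As $z$ is constant on $\Sigma_t$, we have $\osc(x',\Sigma_t)\leq2\delta$. The term $s=t$ in
the definition of $G_t$ shows that $\Psi_t(x')\geq R_t(x')+x'(t)\geq r-2\delta$. On the
other hand, $\sum_{u\in A_t}\Psi_u(x')\leq r$ by Lemma \ref{l4}(iv). Therefore
\begin{equation}
\label{e8} \Big\|\sum_{u\in A_t}\Psi_u(x')y(u)-ry\Big\|\leq4\delta.
\end{equation}
The node $t$ is active at $x'$, so $c$ is active at both $x$ and $x'$. By Lemma \ref{l4},
\[ F(x')-F(x)=\big(p(t)-\Psi_c(x)\big)y(c)+\sum_{u\in A_t}\Psi_u(x')y(u)
-\sum_{u\in A_c\setminus\{c\}}\Psi_u(x)y(u). \]
From (\ref{e8}) and parts (a) and (d) of Lemma \ref{l6} we conclude that
$\|F(x')-F(x)-ry\|\leq6\delta\leq\ee/2$. Hence $\|F(x')-F(x)-v\|\leq\ee$.
\end{proof}


\section{Proof of Theorem \ref{t1}}

Throughout this section $X$ is a separable Banach space with non-separable dual. We give
$B_{X^*}$ its weak* topology, and we fix a compatible metric $\rho$ and a countable basis
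$(U_n)$. Diameters are always taken with respect to the norm. For a compact set
$K\subseteq B_{X^*}$ let
\[ \mathbb{D}(K)=K\setminus\bigcup\big\{U_n:\diam(K\cap U_n)\leq\tfrac12\big\}. \]
This is the derivative $\mathbb{D}_{1/2}$ of \cite{Do}, a variant of the one introduced by
W. Szlenk \cite{Sz}. Starting from $B_{X^*}$ and taking intersections at limit stages, we
obtain a decreasing transfinite sequence of compact sets. It stabilizes at a countable
ordinal. Let $P$ be its final value.
\begin{lem}
\label{l8} The set $P$ is non-empty. Moreover, if $U$ is a non-empty relatively open
subset of $P$ and $E$ is a finite-dimensional subspace of $X^*$, then there are
$x^*\in U$ and $z\in X$ such that
\[ \|z\|\leq10, \qquad x^*(z)=1, \qquad e^*(z)=0 \ \text{ for all } e^*\in E. \]
\end{lem}
\begin{proof}
There are countably many stages, and countably many pieces are removed at each of them.
Thus $B_{X^*}\setminus P$ is a countable union of sets of diameter at most $1/2$. Since
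$X^*$ is non-separable, a transfinite application of Riesz's lemma gives an uncountable
subset of $B_{X^*}$ whose points are at mutual distances greater than $1/2$. Hence
$P\neq\varnothing$.

Fix $u^*\in U$. Enlarging $E$, we may assume that $u^*\in E$. As $\mathbb{D}(P)=P$, every
relative neighborhood of $u^*$ in $P$ has diameter greater than $1/2$. So there is a
sequence $(u_n^*)$ in $U$ which converges weak* to $u^*$ and satisfies
$\|u_n^*-u^*\|>1/4$.

Suppose that $\dist(u_n^*,E)\leq1/10$ for all $n$. Write $u_n^*-u^*=e_n^*+w_n^*$ with
$e_n^*\in E$ and $\|w_n^*\|\leq1/10$. Along a subsequence, $(e_n^*)$ converges in norm to
some $e^*$. Then $(w_n^*)$ converges weak* to $-e^*$, and so $\|e^*\|\leq1/10$. It follows
that $\liminf_n\|u_n^*-u^*\|\leq1/5$, which is impossible.

Hence some $x^*\in U$ satisfies $\dist(x^*,E)>1/10$. Since $E$ is weak* closed, this
distance is the norm of the restriction of $x^*$ to the subspace of $X$ annihilated by
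$E$. The existence of $z$ follows.
\end{proof}
We now carry out the selection inside $P$. The next lemma is a version, for the countably
branching tree, of Stegall's construction \cite{St}. We give the proof because we need
this particular form.
\begin{lem}
\label{l9} For every $\ee>0$ there are a linear operator $T:X\to\ell_\infty(\Sigma)$ with
$\|T\|\leq1$ and a family $(z_t)_{t\in\Sigma}$ in $X$ such that
\begin{enumerate}
\item[(i)] $Tx$ is regular for every $x\in X$,
\item[(ii)] $\|z_t\|\leq10$ and $\|Tz_t-\chi_t\|\leq\ee$ for every $t\in\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Enumerate $\Sigma$ as $(t_n)_{n\in\nn}$ so that each node comes after its proper initial
segments. In particular, $t_0=\varnothing$. By Lemma \ref{l8} we can choose recursively
$x_n^*\in P$ and $z_n\in X$ with the following properties.
\begin{enumerate}
\item[(a)] $\|z_n\|\leq10$, $x_n^*(z_n)=1$, and $x_m^*(z_n)=0$ for all $m<n$.
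\item[(b)] If $n\geq1$ and $t_n^-=t_j$, then $\rho(x_n^*,x_j^*)<2^{-n}$ and
$|x_n^*(z_m)-x_j^*(z_m)|<\ee2^{-n}$ for all $m<n$.
\end{enumerate}
Indeed, condition (b) only asks that $x_n^*$ belong to a certain relative neighborhood of
$x_j^*$ in $P$. Define $(Tx)(t_n)=x_n^*(x)$ and $z_{t_n}=z_n$.

If $t_k\in\Sigma_{t_n}$ and $t_n^-=t_j$, then (b) gives $\rho(x_k^*,x_j^*)<2^{1-n}$. Every
$x\in X$ is uniformly continuous as a function on $(B_{X^*},\rho)$, and (i) follows.

For (ii), fix $m$ and $k$. Among the initial segments of $t_k$ with index at most $m$, let
$t_j$ be the longest. Adding the inequalities in (b) along the path from $t_j$ to $t_k$,
we get $|x_k^*(z_m)-x_j^*(z_m)|\leq\ee$. If $t_m\sqsubseteq t_k$, then $j=m$ and
$x_j^*(z_m)=1$. Otherwise $j<m$ and $x_j^*(z_m)=0$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{t1}]
Let $F$ be given by Proposition \ref{p2}, and let $T$ and $(z_t)$ be given by Lemma
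\ref{l9} for $\ee=10^{-4}$. The map $f=F\circ T$ is $9$-Lipschitz.

Let $x\in X$ and $v\in Y\setminus\{0\}$. Apply Proposition \ref{p2} to the regular function
$Tx$ and the vector $v$, with error $\|v\|/4$. With the resulting nodes and coefficients,
put $z=\sum_{i=1}^3a_iz_{t_i}$. Then $\|z\|\leq2560\,\|v\|$ and
\[ \|f(x+z)-f(x)-v\|\leq\frac{\|v\|}{4}+9\cdot256\cdot10^{-4}\,\|v\|\leq\frac{\|v\|}{2}. \]
For $v=0$ the same estimates hold with $z=0$.

We finish with the usual iteration from the open mapping theorem. Given $x\in X$ and
$y\in Y$, set $x_0=x$. Applying the previous paragraph to $x_n$ and $v=y-f(x_n)$, we
obtain $x_{n+1}$ with
\[ \|x_{n+1}-x_n\|\leq2560\,\|y-f(x_n)\| \ \text{ and } \
\|y-f(x_{n+1})\|\leq\tfrac12\|y-f(x_n)\|. \]
The sequence $(x_n)$ converges, and its limit $x'$ satisfies $f(x')=y$ and
$\|x-x'\|\leq5120\,\|f(x)-y\|$.
\end{proof}


\section{Further Consequences}

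Theorem \ref{t1} concerns the case in which the derivative does not terminate. In the
opposite case the Szlenk index is countable, and Dutrieux \cite{Du} proved the following
boundedness theorem: \textit{for every countable ordinal $\xi$ there is a countable
ordinal $\psi(\xi)$ such that $\sz(Y)\leq\psi(\xi)$ whenever $X$ and $Y$ are separable
Banach spaces, $\sz(X)\leq\xi$, and $Y$ is a Lipschitz quotient of $X$.} The two results
combine as follows.
\begin{cor}
\label{c10} For a separable Banach space $X$ the following are equivalent.
\begin{enumerate}
\item[(i)] The dual of $X$ is non-separable.
\item[(ii)] Every separable complete geodesic metric space is a Lipschitz quotient of $X$.
\item[(iii)] The space $\ell_1$ is a Lipschitz quotient of $X$.
\item[(iv)] Every separable reflexive Banach space is a Lipschitz quotient of $X$.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{t1} gives (i)$\Rightarrow$(iii), and (R1) gives (iii)$\Rightarrow$(i). A
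composition of Lipschitz quotient maps is again such a map, so (R2), applied to $\ell_1$,
gives (iii)$\Rightarrow$(ii). Clearly (ii) implies (iv). Finally, suppose that $X^*$ is
separable. Then $\sz(X)$ is countable. By \cite{Sz}, there is a separable reflexive space
whose Szlenk index exceeds $\psi(\sz(X))$, and by Dutrieux's theorem it is not a Lipschitz
quotient of $X$. Thus (iv) implies (i).
\end{proof}
Say that two Banach spaces are \textit{Lipschitz quotient equivalent} if each is a
Lipschitz quotient of the other.
\begin{cor}
\label{c11} The separable Banach spaces with non-separable dual form a single class under
Lipschitz quotient equivalence. This class is an analytic non-Borel subset of $\sbs$.
\end{cor}
\begin{proof}
Any two such spaces are equivalent by Theorem \ref{t1}. By (R1), none of them is
equivalent to a space with separable dual. So the class is $\sbs\setminus\sd$, and $\sd$
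is co-analytic and non-Borel (see \cite{Bos} and \cite[Theorem 33.24]{Ke}).
\end{proof}
\begin{rem}
In the survey of G. Godefroy, G. Lancien and V. Zizler \cite[Table 4]{GLZ}, the stability
of the containment of $\ell_1$ under Lipschitz \textit{isomorphisms} is listed as an open
question. Theorem \ref{t1} does not decide it. It does show that a positive answer would
have to use more than the existence of Lipschitz quotient maps in both directions, since
$JT$ and $\ell_1$ are Lipschitz quotient equivalent.
\end{rem}
\begin{rem}
We used the separability of $X$ to make the functions $Tx$ regular. We do not know whether
$\ell_1$ is a Lipschitz quotient of every non-separable Banach space which is not Asplund.
\end{rem}


\end{document}
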